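\documentclass[english]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Gel'fand's problem with a positive proportion of the data]{A positive proportion of the local spectral data determines an Anosov surface up to a finite quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Gel'fand's inverse spectral problem when most of the data are lost. Suppose that, on an arbitrarily small open set, a proportion $\delta>0$ of the eigenpairs of a Schr\"odinger operator on an Anosov surface agree with eigenpairs of such an operator on a second Anosov surface. The agreement need only be asymptotic, and no norming constant is known. We prove that the two surfaces cover the same orbifold, the first one with degree at most $1/\delta$. Thus more than half of the data determine an Anosov surface of given area, and one half is optimal. For a generic surface any positive proportion is enough. We also recover the potential, and we treat quarter-pinched manifolds of higher dimension.
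\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ and $(\tilde M,\tilde g)$ be smooth, closed, connected and oriented Riemannian manifolds of dimension $n\ge2$. Every object attached to $M$ has a counterpart on $\tilde M$, marked by a tilde. The observation set $O$ is an open ball of $\mathbb R^n$ whose closure is smoothly embedded in both manifolds. It may be arbitrarily small, and we do not assume that $g=\tilde g$ on $O$.

We write $M=X/\Gamma$, where $X$ is the Riemannian universal cover and $\Gamma$ is the deck group. We fix a lift of $O$ to $X$ and a lift to $\tilde X$, and denote both by $O$. The manifold $M$ is called Anosov if its geodesic flow is Anosov. This is the case when the curvature is negative.

\subsection{The Schr\"odinger operator}
For $q\in C^\infty(M,\mathbb R)$, let $A:=-\Delta_g+q$ act in $L^2(M)$. Its eigenvalues, repeated according to multiplicity, are $\lambda_1\le\lambda_2\le\ldots$. They obey Weyl's law
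\begin{equation}\label{weyl}
\lambda_k\sim C_n\,(k/\vol M)^{2/n},\quad k\to\infty .
\end{equation}
Our statements are unaffected when the same constant is added to $q$ and $\tilde q$, so we assume that $q\ge1$ and $\tilde q\ge1$.

\subsection{Local spectral data}
Let $(\phi_k)$ be an orthonormal basis of $L^2(M)$ with $A\phi_k=\lambda_k\phi_k$. The local spectral data of $A$ are the pairs $(\lambda_k,\phi_k|_O)$, $k\ge1$. Gel'fand's problem is to recover $(M,g,q)$ from them. We ask what can still be recovered when only some of the pairs are available and the normalization is unknown. This is question (Q) of Feizmohammadi and Krupchyk \cite{FK}.

We say that \emph{the data of $A$ match those of $\tilde A$ with density $\delta$} if there are such bases $(\phi_k)$ and $(\tilde\phi_k)$, a set $S\subset\mathbb N$ with
\[
\limsup_{J\to\infty}J^{-1}\#\{k\in S;\ k\le J\}=\delta,
\]
an injection $\sigma:S\to\mathbb N$ and complex numbers $c_k$, such that
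\begin{equation}\label{match}
\varepsilon_k:=k^{-1/n}|\lambda_k-\tilde\lambda_{\sigma(k)}|+\|\phi_k-c_k\tilde\phi_{\sigma(k)}\|_{L^2(O)}\longrightarrow0
\end{equation}
as $k\to\infty$ in $S$. Nothing is assumed about the other eigenpairs or about the size of the $c_k$. By \eqref{weyl}, condition \eqref{match} implies that
\begin{equation}\label{ratio}
\sigma(k)/k\longrightarrow\vol\tilde M/\vol M,\quad k\to\infty,\ k\in S.
\end{equation}

\subsection{Statement of the results}
If $M$ and $\tilde M$ cover a third manifold, the eigenfunctions lifted from it give matching data. Our main result is that, for Anosov surfaces, data can match with positive density only when there is a common quotient.

\begin{theorem}\label{theorem1}
Let $M$ and $\tilde M$ be Anosov surfaces, and assume that the data of $A$ match those of $\tilde A$ with density $\delta>0$. Then there is an isometry $I:\tilde X\to X$ which is the identity on $O$, and the group $\Lambda$ generated by $\Gamma$ and $I\tilde\Gamma I^{-1}$ satisfies
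\begin{equation}\label{index}
[\Lambda:\Gamma]\le1/\delta .
\end{equation}
\end{theorem}

In other words, $M$ and $\tilde M$ are finite Riemannian covers of the compact orbifold $X/\Lambda$, and the two covering maps agree on $O$. When $\Lambda=\Gamma$ this orbifold is $M$ itself, which gives the following uniqueness statement.

\begin{corollary}\label{corollary1}
In Theorem \ref{theorem1}, assume in addition that $\delta>1/2$, or that $\Gamma$ is the full isometry group of $X$. Then the identity of $O$ extends to a Riemannian covering $\tilde M\to M$. This covering is an isometry if $\vol M=\vol\tilde M$, and in particular if $\sigma(k)=k$ for $k\in S$.
\end{corollary}

\begin{remark}
(i) The bound \eqref{index} is attained. If $M\to\tilde M$ is a Riemannian covering of degree $N$ and the potentials equal $1$, then the lifted eigenfunctions have density $1/N$ by \eqref{weyl}.

(ii) The threshold $1/2$ is optimal, even for exact and normalized data. Take a hyperbolic surface $Y$ whose shortest closed geodesic is unique and non-separating. Let $M$ and $\tilde M$ be connected double covers of $Y$ such that this geodesic lifts to a closed curve in $M$ but not in $\tilde M$. They have the same area and different systoles. The eigenfunctions of $Y$ give \eqref{match} with $\delta=1/2$, $c_k=1$ and $\varepsilon_k=0$.

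(iii) A generic metric has no non-trivial local isometry \cite{Su1}, and then $\Gamma$ is the full isometry group of $X$. For such an Anosov metric, Corollary \ref{corollary1} applies to every set $S$ of positive upper density.
\end{remark}

In higher dimension, we call $M$ quarter-pinched if its sectional curvatures lie in an interval $[-b^2,-a^2]$ with $0<a\le b<2a$.

\begin{theorem}\label{theorem2}
Let $n\ge3$, let $M$ and $\tilde M$ be quarter-pinched, and assume that the data of $A$ match those of $\tilde A$ with density $\delta>0$. Then $M$ and $\tilde M$ have finite covers with the same marked length spectrum. If one of them has constant curvature, the conclusions of Theorem \ref{theorem1} and Corollary \ref{corollary1} hold.
\end{theorem}

Condition \eqref{match} is too coarse to determine the potential. One more order of accuracy is enough.

\begin{theorem}\label{theorem3}
In the situation of Theorem \ref{theorem1}, or of the last assertion of Theorem \ref{theorem2}, assume that $\varepsilon_k=o(k^{-1/n})$ along $S$. Then the potentials, lifted to the universal covers, satisfy $\tilde q=q\circ I$.
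\end{theorem}

\begin{remark}
(i) The example $\tilde M=M$, $\tilde q=q+1$ shows that $o(k^{-1/n})$ cannot be replaced by $O(k^{-1/n})$.

(ii) For $n\ge3$ and variable curvature we do not obtain an isometry. The only missing ingredient is marked length spectrum rigidity, that is, the conjecture of Burns and Katok \cite{BuK}. We also leave open whether an infinite set $S$ of density zero is enough to recover the metric.
\end{remark}

\subsection{A short review of earlier work}
The multidimensional Borg--Levinson theorem, in which a potential is recovered from complete boundary spectral data, was proved in \cite{NSU}. Isozaki \cite{Is} showed that finitely many eigenpairs may be omitted. His high-frequency method was extended to asymptotic data in \cite{CS,KKS,BCDKS}. Choulli, Metidji and Soccorsi \cite{CMS} applied it to Robin Laplacians with unbounded potentials and finitely many unknown eigenvalues. The geometry is known in all these works.

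An unknown manifold is recovered from complete data by the boundary control method of Belishev and Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{Ta}. See \cite{KKL,HLOS} for closed manifolds. Katchalov and Kurylev \cite{KK} allow finitely many pairs to be missing.

The works closest to ours are those which dispense with norming constants. In \cite[Theorem 1.11]{FKU} the manifold is recovered from all the eigenpairs, under geometric conditions on the observation set. In \cite{FK} the manifold is known and the potential is recovered. There the observation set must contain a point together with all the points farthest from it, and the omitted eigenvalues of the first operator must be so sparse that the differences of their square roots form a uniformly discrete set of density zero. For the related problem of wave data on disjoint sets, Ylinen \cite{Yl} proves uniqueness under a subexponential lower bound on all eigenfunctions, and shows that uniqueness fails in general. We know of no earlier result in dimension $n\ge2$ that recovers a smooth metric after an arbitrary set of eigenpairs of given positive density has been removed.

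Our starting point is the mechanism of \cite{Is,CMS}. The unknown is read off from a high-frequency limit, so whatever is negligible in that limit may be missing or wrong. In those papers an oscillating solution is expanded over all the eigenfunctions, which is why nearly all the data are needed. We use the known eigenfunctions themselves as the oscillating solutions. The Born term then gives the potential, as it does in \cite{CMS,BCDKS}.

The new part is the analysis of the leading term, which carries the geometry. By switching from one manifold to the other over $O$, we obtain an equivalence relation on phase space. A Hilbert--Schmidt estimate shows that each class has at most $1/\delta$ points over $M$. This gives a finite-valued conjugacy between the geodesic flows on a dense open set, which we extend across the trapped geodesics. For the extension we borrow an idea from the rigidity theory of Anosov systems \cite{KL,Sa,KS}, namely that conjugacies are affine in suitable coordinates on the unstable leaves. We conclude with the marked length spectrum theorems of Guillarmou, Lefeuvre and Paternain \cite{GLP} and of Hamenst\"adt \cite{Ha}.

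\subsection{Outline}
Section \ref{sec-pre} recalls the results we rely on, bounds the size of the equivalence classes, and builds a map intertwining the two geodesic flows. The three theorems are proved in Section \ref{sec-proof}. Appendix \ref{appendixA} contains a lemma on integrals along geodesics.

\section{Preliminaries}\label{sec-pre}

In this section the assumptions of Theorem \ref{theorem1} or of Theorem \ref{theorem2} are in force.

\subsection{Anosov geodesic flows}
Let $Z:=S^*M$, with its contact form $\alpha$ and its Liouville probability measure $\mu$. The geodesic flow, on $Z$ or on any of its covers, is denoted by $\varphi_t$. It is the Reeb flow of $\alpha$. Its stable and unstable bundles are $E^s$ and $E^u$, and the corresponding strong leaves are $W^s(\rho)$ and $W^u(\rho)$. We use the following known facts.

\smallskip
(A1) (See \cite{FH}.) The flow is ergodic and topologically mixing, and its periodic orbits are dense. The bundles $E^s$ and $E^u$ are continuous, complementary Lagrangian subbundles of $(\ker\alpha,d\alpha)$. A curve tangent to one of them stays in a single leaf. Every $\rho'$ near a given point $\rho$ can be written as $\varphi_t\rho_2$ with $\rho_1\in W^u_{\rm loc}(\rho)$, $\rho_2\in W^s_{\rm loc}(\rho_1)$ and $t$ small, and $(\rho_1,\rho_2,t)$ depends continuously on $\rho'$.

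\smallskip
(A2) (See \cite{Kl}.) The cover $X$ is diffeomorphic to $\mathbb R^n$, and two distinct points of $X$ lie on a unique geodesic. Every $\gamma\in\Gamma\setminus\{1\}$ translates exactly one geodesic, its axis, by a length $\ell(\gamma)>0$.

\smallskip
(A3) Two Anosov manifolds $\tilde X/\tilde\Gamma$ and $X/\Gamma$ have the same marked length spectrum if there is an isomorphism $\theta:\tilde\Gamma\to\Gamma$ with $\ell\circ\theta=\tilde\ell$. In each of the following two cases there is then an isometry $I:\tilde X\to X$ with $I\gamma=\theta(\gamma)I$ for all $\gamma\in\tilde\Gamma$. The first case is $n=2$, by \cite[Theorem 1.1]{GLP} and the fact that $\theta$ is induced by a diffeomorphism. The second is when $n\ge3$, both manifolds are negatively curved and one has constant curvature, by \cite{Ha,BCG} and Mostow rigidity.

\smallskip
Both of our flows satisfy, for some $C,c>0$,
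\begin{equation}\label{bunch}
\|d\varphi_{-t}|_{E^u_\rho}\|^2\,\|(d\varphi_{-t}|_{E^u_\rho})^{-1}\|\le Ce^{-ct},\quad t\ge0,\ \rho\in Z.
\end{equation}
For $n=2$ this holds because $E^u$ is a line bundle. In the quarter-pinched case, comparison of Jacobi fields bounds the left side by $Ce^{(b-2a)t}$.

\begin{lemma}\label{lemma-affine}
Let $y\in\tilde Z$, $z\in Z$, and let $\psi:\tilde E^u_y\to E^u_z$ be a $C^2$ map. Suppose that, for some sequence $t_j\to\infty$, the maps $\psi_j:=d\varphi_{-t_j}\circ\psi\circ d\tilde\varphi_{t_j}$ are bounded in $C^2$ on a ball of fixed radius about $0$, and that the $d\psi_j(0)$ have uniformly bounded inverses. Then $\psi$ is affine.
\end{lemma}

\begin{proof}
Put $L:=d\psi(0)$, $L_j:=d\psi_j(0)$ and $D_j:=d\tilde\varphi_{-t_j}|_{\tilde E^u_y}$. On the unstable space at $\varphi_{-t_j}z$ we have $d\varphi_{t_j}=LD_j^{-1}L_j^{-1}$. For fixed $v$ and large $j$, Taylor's formula gives
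\begin{align*}
|\psi(v)-\psi(0)-Lv|&=\big|d\varphi_{t_j}\big(\psi_j(D_jv)-\psi_j(0)-L_jD_jv\big)\big|\\
&\le C\|D_j^{-1}\|\,\|D_j\|^2|v|^2 .
\end{align*}
The right side tends to $0$ by \eqref{bunch}.
\end{proof}

Under \eqref{bunch}, the non-stationary linearization theorem \cite[Proposition 4.1]{Sa} applies to $\varphi_{-1}$ and $W^u$ (see \cite{KL} for one-dimensional leaves). It provides smooth diffeomorphisms $\Phi_\rho:E^u_\rho\to W^u(\rho)$ which depend continuously on $\rho$ in the $C^\infty$ topology on compact sets and satisfy
\begin{equation}\label{lin}
\Phi_\rho(0)=\rho,\quad d\Phi_\rho(0)=\mathrm{Id},\quad \varphi_t\circ\Phi_\rho=\Phi_{\varphi_t\rho}\circ d\varphi_t,\quad t\in\mathbb Z.
\end{equation}
As observed in \cite{KS},
\begin{equation}\label{aff}
\Phi_{\rho'}^{-1}\circ\Phi_\rho\ \text{ is affine whenever }\rho'\in W^u(\rho).
\end{equation}
To see this, apply Lemma \ref{lemma-affine} with both flows equal to $\varphi$ and $t_j=j$. Then $\psi_j=\Phi_{\varphi_{-j}\rho'}^{-1}\circ\Phi_{\varphi_{-j}\rho}$. The required bounds hold because $Z$ is compact and the leafwise distance between $\varphi_{-j}\rho$ and $\varphi_{-j}\rho'$ tends to $0$.

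By time reversal, all of this also holds for the stable leaves.

\subsection{High-frequency analysis of the data}
The operator $P:=A^{1/2}$ is a classical pseudodifferential operator with principal symbol $|\xi|_g$. We set $\tau_k:=\lambda_k^{1/2}$. We fix a linear quantization which assigns to $a\in C^\infty(Z)$ a classical operator $\Op(a)$ of order $0$, with principal symbol $a$ and microsupport in $\supp a$. The sign $\equiv$ denotes equality modulo compact operators on $L^2$. Recall that compact operators send weakly null sequences to null sequences.

We have $\Op(a)\Op(b)\equiv\Op(ab)$ and $\Op(a)^*\equiv\Op(\bar a)$. Moreover,
\begin{equation}\label{ess}
\|\Op(a)v_k\|\le\sup|a|\,\|v_k\|+o(1)\quad\text{if }v_k\rightharpoonup0 .
\end{equation}
By Egorov's theorem, $e^{itP}\Op(a)e^{-itP}$ is a pseudodifferential operator with principal symbol $a\circ\varphi_t$ and microsupport in $\varphi_{-t}(\supp a)$. We refer to \cite{Tay} for these facts.

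Since the flow is ergodic, the quantum ergodicity theorem applies \cite{Sh,Ze,CdV} (see \cite{Su2} for general elliptic operators of order one). It gives a set of integers of density one along which
\begin{equation}\label{qe}
\|\Op(a)\phi_k\|^2\longrightarrow\int_Z|a|^2d\mu\quad\text{for every }a\in C^\infty(Z).
\end{equation}

For $k\in S$ we write $\tilde u_k:=c_k\tilde\phi_{\sigma(k)}$. From \eqref{weyl} and \eqref{match},
\begin{equation}\label{close}
|\tau_k-\tilde\tau_{\sigma(k)}|+\|\phi_k-\tilde u_k\|_{L^2(O)}\le C\varepsilon_k .
\end{equation}

\begin{lemma}\label{lemma-red}
After removing a set of density zero from $S$, the convergence \eqref{qe} holds along $S$ and the $c_k$ are bounded. Moreover, $g=\tilde g$ on $O$.
\end{lemma}

\begin{proof}
Remove the indices $k$ such that $k$ is exceptional for \eqref{qe} on $M$, or $\sigma(k)$ is exceptional for \eqref{qe} on $\tilde M$. They have density zero, because $\sigma$ is injective and $\sigma(k)\le Ck$ by \eqref{ratio}. For the remaining large $k$, the norm $\|\tilde\phi_{\sigma(k)}\|_{L^2(O)}$ is bounded below. Hence the $c_k$ are bounded by \eqref{close}.

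Let $\zeta\in C_c^\infty(O)$. The functions $\zeta(\phi_k-\tilde u_k)$ are $o(1)$ in $L^2$ and $O(\tau_k^3)$ in $H^3$, so they are $o(\tau_k^2)$ in $H^2$. As $[A,\zeta]$ and $[\tilde A,\zeta]$ are of order one, we have in $L^2$
\[
\tau_k^{-2}\tilde A(\zeta\phi_k)=\tau_k^{-2}\tilde A(\zeta\tilde u_k)+o(1)=\zeta\tilde u_k+o(1)=\tau_k^{-2}A(\zeta\phi_k)+o(1).
\]
Thus $(A-\tilde A)\zeta A^{-1}\phi_k\to0$ along $S$. The operator $(A-\tilde A)\zeta A^{-1}$ has order $0$ on $M$, and its principal symbol on $Z$ is $\zeta(1-|\xi|_{\tilde g}^2)$. This symbol vanishes by \eqref{qe}.
\end{proof}

From now on $S$ is reduced as in Lemma \ref{lemma-red}, which does not change $\delta$. The set $\Sigma:=S^*O$ is an open subset of each of $Z$, $\tilde Z$, $S^*X$ and $S^*\tilde X$.

\subsection{An equivalence relation with finite classes}
Consider the disjoint unions $\mathbf M:=M\sqcup\tilde M$ and $\mathbf Z:=Z\sqcup\tilde Z$, and put $\mathbf P:=P\oplus\tilde P$. In this subsection $\varphi_t$ and $\Op$ act on each component separately. The functions $\mathbf u_k:=(\phi_k,\tilde u_k)\in L^2(\mathbf M)$ satisfy, as $k\to\infty$ in $S$,
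\begin{equation}\label{quasi}
\mathbf u_k\rightharpoonup0,\qquad e^{it\mathbf P}\mathbf u_k=e^{it\tau_k}\mathbf u_k+o(1),\quad t\in\mathbb R .
\end{equation}

Let $\iota$ be the isometry which exchanges the two copies of $O$ in $\mathbf M$. We use the same letter for its lift, which exchanges the two copies of $\Sigma$ in $\mathbf Z$. For $t\in\mathbb R$, the map
\[
\iota_t:=\varphi_{-t}\circ\iota\circ\varphi_t
\]
is a smooth involution of an open subset of $\mathbf Z$. A \emph{transition} is the identity of $\mathbf Z$ or a finite composition of maps $\iota_t$, on its natural open domain. Transitions preserve the contact form, and the conjugate of a transition by $\varphi_t$ is a transition. We write $\rho\sim\rho'$ if some transition sends $\rho$ to $\rho'$. This is a flow-invariant equivalence relation on $\mathbf Z$.

Let $\mathcal A$ be the set of bounded operators $F$ on $L^2(\mathbf M)$ which preserve $H^1(\mathbf M)$ and for which $[\mathbf P,F]$ is bounded on $L^2(\mathbf M)$. It is an algebra, it contains every $\Op(a)$, and it is stable under conjugation by $e^{it\mathbf P}$.

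\begin{lemma}\label{lemma-F}
Let $\chi$ be a transition defined at $\rho$. There are a neighborhood $W$ of $\rho$ in the domain of $\chi$ and an operator $F\in\mathcal A$ with $\|F\|\le1$ such that, for every $a\in C_c^\infty(W)$,
\begin{gather}
\Op(a)F\equiv F\Op(a\circ\chi^{-1}),\label{F1}\\
\Op(a)(F-1)\mathbf u_k\longrightarrow0\quad\text{along }S.\label{F2}
\end{gather}
\end{lemma}

\begin{proof}
For the identity, take $F=1$. For $\chi=\iota$, choose a smooth function $0\le\zeta\le1$, compactly supported in the two copies of $O$ and equal to $1$ on a neighborhood of the base point of $\rho$. Let $W$ lie over this neighborhood, and set $Fu:=\zeta\cdot(u\circ\iota)$. Since $\iota$ is an isometry, $\|F\|\le1$. Since $\iota$ preserves the principal symbol of $\mathbf P$, we have $F\in\mathcal A$. Property \eqref{F1} is the invariance of principal symbols under diffeomorphisms. Finally, $F\mathbf u_k-\zeta\mathbf u_k\to0$ by \eqref{close} and $\Op(a)(1-\zeta)\equiv0$, which gives \eqref{F2}.

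Suppose that $(W,F)$ works for $\chi$ at $\rho$. Then $\varphi_{-t}W$ and $F':=e^{it\mathbf P}Fe^{-it\mathbf P}$ work for $\varphi_{-t}\chi\varphi_t$ at $\varphi_{-t}\rho$. Indeed, \eqref{F1} follows from Egorov's theorem. For $a\in C_c^\infty(W)$, Egorov's theorem and \eqref{quasi} give
\[
\Op(a\circ\varphi_t)(F'-1)\mathbf u_k=e^{-it\tau_k}e^{it\mathbf P}\Op(a)(F-1)\mathbf u_k+o(1)=o(1).
\]
This proves the lemma for every $\iota_t$.

Suppose now that $(W_1,F_1)$ works for $\chi_1$ at $\rho$, and $(W_2,F_2)$ for $\chi_2$ at $\chi_1\rho$. For $\chi_2\circ\chi_1$ take $W:=W_1\cap\chi_1^{-1}W_2$ and $F:=F_1F_2$. We obtain \eqref{F1} by applying it to $F_1$ and then to $F_2$. Moreover,
\[
\Op(a)(F-1)\mathbf u_k=F_1\Op(a\circ\chi_1^{-1})(F_2-1)\mathbf u_k+\Op(a)(F_1-1)\mathbf u_k+o(1),
\]
and both terms on the right tend to $0$.
\end{proof}

The lemma says that, for $k\in S$, the behavior of $\phi_k$ near a point of $Z$ dictates its behavior near all equivalent points. There is limited room for orthonormal functions with this property.

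\begin{proposition}\label{proposition1}
Every equivalence class contains at most $1/\delta$ points of $Z$.
\end{proposition}

\begin{proof}
Let $\rho_1,\ldots,\rho_N\in Z$ be distinct and equivalent. Choose transitions $\chi_j$ with $\chi_j\rho_1=\rho_j$, and let $(W_j,F_j)$ be given by Lemma \ref{lemma-F} at $\rho_1$. Choose $b_j\in C^\infty(Z,[0,1])$ with disjoint supports and $b_j=1$ near $\rho_j$. Then choose a real function $a\ne0$ in $C_c^\infty(Z\cap W_1\cap\dots\cap W_N)$ such that $b_j=1$ on $\chi_j(\supp a)$ for every $j$. Set
\[
G:=\frac1N\sum_{j=1}^NF_j\Op(b_j),\qquad T:=\Op(a)G,\qquad m:=\int_Za^2d\mu>0 .
\]
The operator $T$ belongs to $\mathcal A$, vanishes on $L^2(\tilde M)$ and has range in $L^2(M)$. We regard it as an operator on $L^2(M)$.

By \eqref{F1} we have $\Op(a)F_j\Op(b_j)\equiv\Op(a)F_j$. Hence \eqref{F2} gives $T\phi_k=T\mathbf u_k=\Op(a)\phi_k+o(1)$ along $S$. With \eqref{qe}, this yields
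\begin{equation}\label{lower}
\limsup_{J\to\infty}\frac1J\sum_{k\le J}\|T\phi_k\|^2\ge\delta m .
\end{equation}

We next estimate the adjoint. The supports of the $b_j$ are disjoint, so
\[
GG^*\equiv N^{-2}\sum_{j=1}^NF_j\Op(b_j^2)F_j^* .
\]
The functions $v_l:=\Op(a)^*\phi_l$ tend weakly to $0$ as $l\to\infty$ in $\mathbb N$. From \eqref{ess} and $\|F_j\|\le1$ we get
\[
\|T^*\phi_l\|^2=(GG^*v_l,v_l)\le N^{-1}\|v_l\|^2+o(1).
\]
The bounded sequence $\|v_l\|^2$ tends to $m$ along a set of density one. Therefore
\begin{equation}\label{upper}
\limsup_{J\to\infty}\frac1J\sum_{l\le J}\|T^*\phi_l\|^2\le\frac mN .
\end{equation}

To compare the two sums, fix $\eta>0$. By \eqref{weyl}, for large $J$ we have $\tau_l-\tau_k\ge c_\eta J^{1/n}$ whenever $k\le J$ and $l>(1+\eta)J$. Also, $(\tau_l-\tau_k)(T\phi_k,\phi_l)=([P,T]\phi_k,\phi_l)$. We expand $T\phi_k$ in the basis $(\phi_l)$ and split the sum at $l=(1+\eta)J$, which gives
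\[
\sum_{k\le J}\|T\phi_k\|^2\le\sum_{l\le(1+\eta)J}\|T^*\phi_l\|^2+c_\eta^{-2}\|[P,T]\|^2J^{1-2/n}.
\]
Together with \eqref{lower} and \eqref{upper}, this shows that $\delta\le(1+\eta)/N$. We let $\eta\to0$.
\end{proof}

\subsection{Intertwining the geodesic flows}
Transitions carry no information about geodesics that never meet $O$, and we have no a priori bound on their derivatives near such geodesics. The next result overcomes this.

\begin{proposition}\label{proposition2}
There are a subgroup $\Gamma_0\subset\tilde\Gamma$ of finite index, a homomorphism $\theta:\Gamma_0\to\Gamma$ and a continuous map $K:S^*\tilde X\to S^*X$ such that
\begin{equation}\label{K}
K|_\Sigma=\mathrm{Id},\qquad K\tilde\varphi_t=\varphi_tK,\qquad K\gamma=\theta(\gamma)K
\end{equation}
for all $t\in\mathbb R$ and $\gamma\in\Gamma_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a finite covering of a dense open set.}
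For $y\in\tilde Z$, let $\mathcal C(y):=\{z\in Z;\ z\sim y\}$. This set is nonempty for $y\in\Sigma$. By Proposition \ref{proposition1}, its cardinality has a finite maximum $N\ge1$. Let $\mathcal U\subset\tilde Z$ be the set where the maximum is attained.

For $y\in\mathcal U$, choose transitions $\kappa_1,\ldots,\kappa_N$ which send $y$ to the points of $\mathcal C(y)$. For $y'$ near $y$, the points $\kappa_i(y')$ are distinct and lie in $\mathcal C(y')$. They exhaust $\mathcal C(y')$, by the maximality of $N$. Hence $\mathcal U$ is open, and
\[
\{(y,z);\ y\in\mathcal U,\ z\in\mathcal C(y)\}\longrightarrow\mathcal U
\]
is a covering with $N$ sheets. If $y\mapsto(y,\kappa(y))$ is a continuous local section, we call $\kappa$ a \emph{branch}. Branches are smooth and preserve the contact forms. If $\kappa$ is a branch, so is $\varphi_{-t}\kappa\tilde\varphi_t$. The set $\mathcal U$ is nonempty, open and invariant, so it is dense by ergodicity.

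\smallskip
\emph{Step 2: branches are affine along leaves.}
Call $y\in\mathcal U$ recurrent if it is recurrent for both $\tilde\varphi_1$ and $\tilde\varphi_{-1}$. Such points are dense, by Poincar\'e's theorem. Fix one, and choose integers $t_j\to\infty$ with $y_j:=\tilde\varphi_{-t_j}y\to y$. Let $B$ be a small ball about $y$ with $\overline B\subset\mathcal U$. Let $\kappa$ be a branch defined near $y$, and put $z:=\kappa(y)$ and $z_j:=\varphi_{-t_j}z$.

Near $y_j$, the branch $\varphi_{-t_j}\kappa\tilde\varphi_{t_j}$ agrees with one of the $N$ branches on $B$. Passing to a subsequence, we may assume that this is always the same branch $\kappa_*$. For $v\in\tilde E^u_y$ we then have
\[
d\varphi_{-t_j}(d\kappa\,v)=d\kappa_*(d\tilde\varphi_{-t_j}v)\longrightarrow0,
\]
which forces $d\kappa\,v\in E^u_z$. By density and continuity, every branch maps $\tilde E^u$ onto $E^u$ at every point of its domain. In the same way it maps $\tilde E^s$ onto $E^s$.

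Each point of $\tilde W^u(y)$ is sent into $B$ by $\tilde\varphi_{-t_j}$ for large $j$, so the whole leaf lies in $\mathcal U$. The leaf is simply connected. Hence $\kappa$ has a unique continuation along it, which we still call $\kappa$, and this continuation takes values in $W^u(z)$. Set $\psi:=\Phi_z^{-1}\circ\kappa\circ\tilde\Phi_y$.

There is $r>0$ such that the disc $\tilde\Phi_{y_j}(\{|v|\le r\})$ lies in $B$ for all large $j$. On this disc, $\varphi_{-t_j}\kappa\tilde\varphi_{t_j}$ and $\kappa_*$ are continuations of the same germ, so they agree. By \eqref{lin},
\[
d\varphi_{-t_j}\circ\psi\circ d\tilde\varphi_{t_j}=\Phi_{z_j}^{-1}\circ\kappa_*\circ\tilde\Phi_{y_j}\quad\text{on }\{|v|\le r\}.
\]
For small $r$ these maps are bounded in $C^2$. Their differentials at $0$ are restrictions of $d\kappa_*(y_j)$, so they have bounded inverses. Lemma \ref{lemma-affine} now gives
\begin{equation}\label{kaff}
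\kappa=\Phi_z\circ d\kappa(y)\circ\tilde\Phi_y^{-1}\quad\text{on }\tilde W^u(y).
\end{equation}
The analogous identity holds on $\tilde W^s(y)$.

\smallskip
\emph{Step 3: transport of jets.}
Let $\mathcal J$ be the space of triples $(y,z,L)$, where $y\in\tilde Z$, $z\in Z$, and $L:T_y\tilde Z\to T_zZ$ is a linear isomorphism with
\[
L^*\alpha=\tilde\alpha,\quad L^*d\alpha=d\tilde\alpha,\quad L\tilde E^s_y=E^s_z,\quad L\tilde E^u_y=E^u_z .
\]
We denote its fiber over $y$ by $\mathcal J_y$. Such a map $L$ preserves the Reeb vector, and $d\alpha$ puts $E^s$ and $E^u$ in duality. So every isomorphism $\tilde E^u_y\to E^u_z$ extends to exactly one $L$, and the extension is continuous in all the data. The same is true of isomorphisms $\tilde E^s_y\to E^s_z$.

For $y'\in\tilde W^u(y)$ we define $H^u_{y,y'}:\mathcal J_y\to\mathcal J_{y'}$ as follows. Given $(y,z,L)$, put $f:=\Phi_z\circ L\circ\tilde\Phi_y^{-1}$ and set
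\[
H^u_{y,y'}(y,z,L):=(y',f(y'),L'),\quad\text{where } L'|_{\tilde E^u_{y'}}=df(y').
\]
By \eqref{aff} we have $f=\Phi_{f(y')}\circ L'\circ\tilde\Phi_{y'}^{-1}$. Hence $H^u_{y,y'}$ is a bijection with inverse $H^u_{y',y}$. If $y'=\tilde\Phi_y(v)$, then
\[
f(y')=\Phi_z(Lv),\qquad df(y')=d\Phi_z(Lv)\circ L\circ d\tilde\Phi_y(v)^{-1},
\]
so the transported triple depends continuously on $(y,z,L,v)$. We define $H^s_{y,y'}$ along stable leaves in the same way. We also have a flow on $\mathcal J$,
\[
H_t(y,z,L):=(\tilde\varphi_ty,\ \varphi_tz,\ d\varphi_t\circ L\circ d\tilde\varphi_{-t}).
\]

\smallskip
\emph{Step 4: a finite covering of $\tilde Z$.}
Let $\mathcal R_0$ be the set of triples $(y,\kappa(y),d\kappa(y))$, where $\kappa$ is a branch defined at $y$. By Step 2, $\mathcal R_0\subset\mathcal J$. Let $\mathcal R$ be its closure in $\mathcal J$, with fibers $\mathcal R_y$. Locally over $\mathcal U$, the set $\mathcal R_0$ is the union of $N$ disjoint continuous sections. Thus $\#\mathcal R_y=N$ for $y\in\mathcal U$.

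The flow $H_t$ preserves $\mathcal R_0$, and hence $\mathcal R$. By \eqref{kaff}, the maps $H^u_{y,y'}$ send points of $\mathcal R_0$ over a recurrent $y$ into $\mathcal R_0$. Such points are dense in $\mathcal R$. The continuity noted in Step 3 therefore gives $H^u_{y,y'}\mathcal R_y\subset\mathcal R_{y'}$ for all $y\in\tilde Z$ and $y'\in\tilde W^u(y)$. Exchanging $y$ and $y'$, we get equality. The same holds for $H^s$.

Now let $y\in\tilde Z$ be arbitrary. For $y'$ near $y$, take $(y_1,y_2,t)$ as in (A1) and put
\[
H_{y,y'}:=H_t\circ H^s_{y_1,y_2}\circ H^u_{y,y_1}.
\]
This is a bijection of $\mathcal R_y$ onto $\mathcal R_{y'}$. So $\#\mathcal R_y$ is locally constant, and it equals $N$ everywhere because $\tilde Z$ is connected. The maps $y'\mapsto H_{y,y'}e$, $e\in\mathcal R_y$, are $N$ disjoint continuous sections, and they exhaust $\mathcal R$ over a neighborhood of $y$. Hence $\mathcal R\to\tilde Z$ is a covering with $N$ sheets.

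\smallskip
\emph{Step 5: lifting.}
On $\Sigma\cap\mathcal U$ the map $\iota$ is a branch. Since $\mathcal U$ is dense and the stable and unstable bundles are continuous, $s(\rho):=(\rho,\rho,\mathrm{Id})$ defines a continuous section of $\mathcal R$ over all of $\Sigma$.

Both $O$ and $\tilde X$ are contractible, so the inclusion $\Sigma\subset S^*\tilde X$ induces an isomorphism of fundamental groups. By the lifting criterion, the projection $S^*\tilde X\to\tilde Z$ has a lift $\hat s:S^*\tilde X\to\mathcal R$ which extends $s$. This projection has at most $N$ lifts, and $\tilde\Gamma$ permutes them. Therefore $\Gamma_0:=\{\gamma\in\tilde\Gamma;\ \hat s\gamma=\hat s\}$ has finite index.

Compose $\hat s$ with $(y,z,L)\mapsto z$. We obtain a $\Gamma_0$-invariant map $S^*\tilde X\to Z$ which restricts to the inclusion on $\Sigma$. By the lifting criterion again, it lifts to a map $K:S^*\tilde X\to S^*X$ equal to the identity on $\Sigma$. Uniqueness of path lifting gives $\hat s\tilde\varphi_t=H_t\hat s$, and then $K\tilde\varphi_t=\varphi_tK$. For $\gamma\in\Gamma_0$, the maps $K\gamma$ and $K$ lift the same map. Hence $K\gamma=\theta(\gamma)K$ for a unique $\theta(\gamma)\in\Gamma$, and uniqueness makes $\theta$ a homomorphism.
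\end{proof}

\section{Proof of Theorems \ref{theorem1}, \ref{theorem2} and \ref{theorem3}}\label{sec-proof}

\subsection{Proof of Theorem \ref{theorem1}}\label{sec-pr1}
Let $\Gamma_0$, $\theta$ and $K$ be given by Proposition \ref{proposition2}.

\smallskip
\emph{Step 1: the marked length spectrum.}
Let $\gamma\in\Gamma_0\setminus\{1\}$, and let $\rho\in S^*\tilde X$ point along its axis, so that $\gamma\rho=\tilde\varphi_{\tilde\ell(\gamma)}\rho$. By \eqref{K},
\begin{equation}\label{axis}
\theta(\gamma)K\rho=\varphi_{\tilde\ell(\gamma)}K\rho .
\end{equation}
There is no closed geodesic in $X$. Hence $\theta(\gamma)\ne1$, and $\ell(\theta(\gamma))=\tilde\ell(\gamma)$. In particular $\theta$ is injective.

The $n$-manifolds $\tilde X/\Gamma_0$ and $X/\theta(\Gamma_0)$ are aspherical and have isomorphic fundamental groups, so they are homotopy equivalent. The first is closed and oriented. The second thus has nonzero homology in degree $n$, and is closed too. We have found finite covers of $\tilde M$ and $M$ with the same marked length spectrum.

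\smallskip
\emph{Step 2: the isometry.}
Finite covers of Anosov manifolds are Anosov. By (A3) there is an isometry $I:\tilde X\to X$ with $I\gamma=\theta(\gamma)I$ for $\gamma\in\Gamma_0$. Let $I_*$ be its lift to the cosphere bundles. Both $K$ and $I_*$ are $\theta$-equivariant and $\Gamma_0$ is cocompact, so the distance between the base points of $K\rho$ and $I_*\rho$ is at most a constant $C$.

If $\rho$ is as in Step 1, then \eqref{axis} also holds with $I_*$ in place of $K$. The axis of $\theta(\gamma)$ is unique, so
\begin{equation}\label{shift}
I_*\rho=\varphi_tK\rho\quad\text{for some }t\in[-C,C].
\end{equation}
Such $\rho$ are dense by (A1). Hence \eqref{shift} holds for every $\rho\in S^*\tilde X$. For $x\in O$, the map $K$ is the identity on $S_x^*O$. Thus $I(x)$ lies on every geodesic of $X$ through $x$, and (A2) gives $I(x)=x$.

\smallskip
\emph{Step 3: the index.}
Identify $\tilde X$ with $X$ by means of $I$. Then $\Gamma_0\subset\Gamma\cap\tilde\Gamma$, and $\Lambda$ is generated by $\Gamma$ and $\tilde\Gamma$. Let $p:S^*X\to Z$ and $\tilde p:S^*X\to\tilde Z$ be the projections. Let $\mathcal G$ be the set of $\rho\in S^*X$ such that $\varphi_t\rho\in\Gamma_0\Sigma$ for some $t$. It is open, and it is dense because the geodesic flow of $X/\Gamma_0$ is ergodic. For such $\rho$ and $t$ we have $\iota_t(p\rho)=\tilde p\rho$. Hence
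\begin{equation}\label{pp}
p\rho\sim\tilde p\rho,\quad\rho\in\mathcal G .
\end{equation}

The group $\Lambda$ is countable, and the fixed set of a non-trivial isometry is closed and nowhere dense in $S^*X$. By Baire's theorem there is $\rho$ with trivial stabilizer in $\Lambda$ and $\Lambda\rho\subset\mathcal G$. Let $\beta\in\Lambda$. For $\gamma\in\Gamma$ we have $p(\gamma\beta\rho)=p(\beta\rho)$. For $\gamma\in\tilde\Gamma$, \eqref{pp} gives
\[
p(\gamma\beta\rho)\sim\tilde p(\gamma\beta\rho)=\tilde p(\beta\rho)\sim p(\beta\rho).
\]
By induction on word length, all the points of $p(\Lambda\rho)$ are equivalent. They are in bijection with the cosets of $\Gamma$ in $\Lambda$. Proposition \ref{proposition1} now yields \eqref{index}. \qed

\smallskip
Under either hypothesis of Corollary \ref{corollary1} we get $\Lambda=\Gamma$. So $\tilde\Gamma\subset\Gamma$, and $I$ induces a covering $\tilde M\to M$ of degree $\vol\tilde M/\vol M$. In view of \eqref{ratio}, this proves the corollary.

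\subsection{Proof of Theorem \ref{theorem2}}
Section \ref{sec-pre} covers quarter-pinched manifolds, and Step 1 of Section \ref{sec-pr1} is valid in every dimension. This proves the first assertion. The assumption $n=2$ entered Steps 2 and 3 only through (A3). If one of the manifolds has constant curvature, the second case of (A3) applies to the two finite covers, and these steps carry over unchanged. \qed

\subsection{Proof of Theorem \ref{theorem3}}
We keep the identification $\tilde X=X$ and work on the Anosov manifold $M_0:=X/\Gamma_0$. It is a finite cover of both $M$ and $\tilde M$, and $O$ embeds in it. In this subsection $q$ and $\tilde q$ denote the potentials lifted to $M_0$, and
\[
P:=(-\Delta+q)^{1/2},\qquad\tilde P:=(-\Delta+\tilde q)^{1/2},\qquad V:=(\tilde q-q)/2
\]
on $M_0$. For $k\in S$, let $u_k$ and $\tilde u_k$ be the lifts of $\phi_k$ and $c_k\tilde\phi_{\sigma(k)}$. They are eigenfunctions of $P$ and $\tilde P$, and they are bounded in $L^2(M_0)$. By \eqref{close} and our assumption, $w_k:=u_k-\tilde u_k$ satisfies
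\begin{equation}\label{fine}
|\tau_k-\tilde\tau_{\sigma(k)}|+\|w_k\|_{L^2(O)}=o(\tau_k^{-1}),\qquad\|w_k\|_{H^{-2}(M_0)}=O(\tau_k^{-2}).
\end{equation}

We first derive a Born formula. The operator $R:=\tilde P-P$ has order at most $0$ and satisfies $\tilde PR+RP=2V$. Comparing symbols, we see that $R$ has order $-1$ and that $Q:=RP$ has principal symbol $V$. Put $U_k(t):=e^{it(\tilde P-\tau_k)}$ and fix $t>0$. Since $(\tilde P-\tau_k)u_k=\tau_k^{-1}Qu_k$, we have
\[
\tau_k(U_k(t)-1)u_k=i\int_0^tU_k(s)Qu_k\,ds=i\int_0^te^{is\tilde P}Qe^{-is\tilde P}\,U_k(s)u_k\,ds .
\]
The first equality shows that $U_k(s)u_k=u_k+O(\tau_k^{-1})$, uniformly for $s\in[0,t]$. We insert this in the last integral and use Egorov's theorem, which gives
\begin{equation}\label{born}
\tau_k(U_k(t)-1)u_k=i\Op(V_t)u_k+o(1),\qquad V_t:=\int_0^tV\circ\varphi_s\,ds .
\end{equation}

Let $a\in C_c^\infty(\Sigma\cap\varphi_{-t}\Sigma)$. Choose $\zeta\in C_c^\infty(O)$ equal to $1$ near the projections of $\supp a$ and of $\varphi_t(\supp a)$. The operators $\Op(a)(1-\zeta)$ and $\Op(a)e^{it\tilde P}(1-\zeta)$ are smoothing, the second one by Egorov's theorem. Hence \eqref{fine} gives
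\[
\Op(a)(U_k(t)-1)w_k=o(\tau_k^{-1}),\qquad(U_k(t)-1)\tilde u_k=o(\tau_k^{-1}).
\]
Applying $\Op(a)$ to \eqref{born}, we conclude that $\Op(aV_t)u_k\to0$ along $S$.

Modulo a compact operator, $\Op(aV_t)$ has its kernel compactly supported in $O\times O$, and $u_k=\phi_k$ on $O$. So \eqref{qe} applies and gives $aV_t=0$. As $a$ and $t$ are arbitrary, $V$ has zero integral along every geodesic segment of $M_0$ with both ends in $O$. Lemma \ref{lemma-ray} below shows that $V=0$. \qed

\appendix
\section{Integrals along geodesics with ends in an open set}\label{appendixA}

\begin{lemma}\label{lemma-ray}
Let $M_0$ be a closed connected Anosov manifold and let $O\subset M_0$ be open and nonempty. If $V\in C^\infty(M_0)$ has zero integral along every geodesic segment with both ends in $O$, then $V=0$.
\end{lemma}

\begin{proof}
Let $c$ be a closed geodesic of length $\ell$, and let $\eta>0$ be small. We use Bowen's specification property \cite{Bo,FH}. It gives $T_\eta>0$ such that, for every integer $m\ge1$, there is a geodesic segment of length at most $m\ell+T_\eta$ which has both ends in $O$ and follows $c$ within distance $\eta$ for a time $m\ell$. The integral of $V$ along this segment vanishes, so
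\[
m\Big|\int_cV\Big|\le m\ell\eta\,\|dV\|_{L^\infty}+T_\eta\|V\|_{L^\infty}.
\]
We divide by $m$, let $m\to\infty$, and then let $\eta\to0$. This gives $\int_cV=0$. By a theorem of Dairbekov and Sharafutdinov \cite{DS}, a smooth function on an Anosov manifold with zero integral along every closed geodesic vanishes identically.
\end{proof}

\end{document}
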